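\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Weak continuity and power series --\\ A solution of the Aron--Herv\'es--Valdivia problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an entire map on a complex Banach space which is weakly continuous on bounded sets is bounded, and weakly uniformly continuous, on bounded sets. This answers a question asked by Aron, Herv\'es and Valdivia in 1983. The boundedness statement holds on every Mackey-complete space. It comes from a sharp local theorem: a holomorphic function which is weakly continuous on the unit ball of a Banach space is bounded on each concentric ball of radius less than $1/3$. The constant $1/3$ is attained on $\ell_1$ and, after renorming, on every separable non-reflexive space. We also show that a Banach space contains no copy of $\ell_1$ exactly when all entire functions bounded on its weakly compact sets are bounded on its bounded sets.
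\end{abstract}

\tableofcontents

\section{Introduction}

An entire function on $\CC^n$ is bounded on every ball. In infinite dimension this fails: the function $\sum_n x_n^n$ is entire on $\ell_2$ and takes the value $2^n$ at $2e_n$. One may try to restore boundedness by asking for continuity in the weak topology, for which balls are at least precompact. This works in reflexive spaces, where closed balls are weakly compact. For general functions it works nowhere else, since Valdivia~\cite{Val77} proved that a Banach space is reflexive as soon as all its weakly continuous real functions are bounded on bounded sets. We show that for holomorphic functions it works in every Banach space.

\paragraph*{Weak continuity on bounded sets.}
Let $X$ and $Y$ be complex Banach spaces. Write $H_w(X,Y)$ for the space of entire maps whose restrictions to bounded sets are continuous from the weak topology to the norm topology. Write $H_{wu}(X,Y)$ for the subspace of maps for which these restrictions are uniformly continuous. Aron, Herv\'es and Valdivia~\cite{AHV83} proved that the two spaces contain the same polynomials, and asked whether
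$$H_w(X,Y)=H_{wu}(X,Y).$$
This amounts to asking whether every element of $H_w(X,Y)$ is bounded on bounded sets.

\paragraph*{Power series.}
In their model of Differential Linear Logic, Kerjean and Tasson~\cite{KT15} work with series of monomials that converge uniformly on the bounded sets of a Mackey-complete space. They call them power series. Their way of recognizing one is to test it against linear forms, to restrict it to the Banach spaces spanned by bounded disks, and to pass bounds from the sum to the monomials by the Cauchy inequality. They obtain in this way that weak and strong convergence in the \emph{codomain} agree.

The question above concerns the weak topology of the \emph{domain}, and we approach it by the same route. The Cauchy inequality now bounds the monomials only near each point of $X$, for the weak topology. To conclude by compactness one would need such bounds near each point of the bidual $X''$. The new ingredient is a mean value inequality (Proposition~\ref{prop:mean}) which, together with completeness, transports the growth of a series from $X''$ back to $X$.

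\paragraph*{Weakly continuous holomorphic maps.}
We obtain the following results.
\begin{itemize}
\item The equality $H_w(X,Y)=H_{wu}(X,Y)$ holds for all complex Banach spaces (Theorem~\ref{thm:ahv}). On any Mackey-complete space, an entire map which is weakly locally bounded on bounded sets is a power series (Theorem~\ref{thm:mackey}).
\item A holomorphic function on the open unit ball of $X$ which is weakly locally bounded on the smaller concentric balls is bounded on those of radius less than $1/3$ (Theorem~\ref{thm:third}). The same holds for upper bounds of plurisubharmonic functions. The constant is optimal (Proposition~\ref{prop:sharp}).
\item Boundedness on weakly compact sets implies boundedness on bounded sets, for all entire functions on $X$, if and only if $X$ contains no copy of $\ell_1$ (Theorem~\ref{thm:l1}).
\end{itemize}

\paragraph*{Related works.}
Dineen~\cite{Din83} answered the question of~\cite{AHV83} for $c_0$, by proving that an entire function on $c_0$ which is bounded on weakly compact sets is bounded on bounded sets. Carri\'on~\cite{Car02} extended this theorem to spaces with a separable dual. He also answered the question for spaces that have the U-property and contain no copy of $\ell_1$~\cite{Car}. To our knowledge these are the best earlier results. They all concern spaces without $\ell_1$, and boundedness on weakly compact sets cannot suffice beyond that class. Our proof places no condition on the space, and it covers in particular $\ell_1$, $L_1$, $C[0,1]$ and $\ell_\infty$.

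Several of the tools are classical. The study of a series through the regularized upper limit of $\frac1n\log|f_n|$ goes back to Hartogs, and to Lelong in infinite dimension (see~\cite{Din99}). Approximating a point of the bidual several times over, each approximation being chosen after the previous ones, is the idea of the theorem of Davie and Gamelin~\cite{DG89}. The triangular systems of Section~\ref{sec:sharp} are those of James~\cite{Jam64}. The treatment of holomorphy on Mackey-complete spaces in~\cite{KT15} builds on Kriegl and Michor~\cite{KM97}.

\paragraph*{Content of the paper.}
Section~\ref{sec:prelim} collects what we need about power series and weak topologies. In Section~\ref{sec:growth} we attach a function on the bidual to a series of monomials, and we show that its values on $X$ control the growth of the series. Section~\ref{sec:main} derives the results listed above. Section~\ref{sec:sharp} gives the examples showing that the constant is optimal and that completeness is needed.

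\section{Preliminaries}\label{sec:prelim}

\subsection{Bounded sets and power series}

All vector spaces are complex. The letters $E$ and $F$ stand for Hausdorff locally convex spaces, and $X$ and $Y$ for Banach spaces. The continuous dual of $E$ is $E'$. The closed unit ball of $X$ is $B$ and its interior is $B^\circ$. We write $\DD$ for the closed unit disc of $\CC$ and $\TT$ for its boundary. Integrals over $\TT$ are taken for the normalized Lebesgue measure.

\paragraph{Mackey-complete spaces.}
A \emph{disk} of $E$ is a bounded absolutely convex set $b$. Its linear span, normed by the gauge of $b$, is denoted by $E_b$. The inclusion $E_b\to E$ is continuous, and every bounded set lies in a closed disk. The space $E$ is \emph{Mackey-complete} when $E_b$ is a Banach space for every closed disk $b$ (see~\cite[2.2]{KM97}). Sequentially complete spaces are Mackey-complete. We also recall Mackey's theorem: a subset of $F$ is bounded if each $\ell\in F'$ is bounded on it.

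\begin{defi}
An \emph{$n$-monomial} from $E$ to $F$ is the restriction to the diagonal of an $n$-linear map that is bounded on bounded sets. A map $f$ from a balanced open set $U\subset E$ to $F$ is \emph{holomorphic} if there are $n$-monomials $f_n$ such that $f(x)=\sum_{n\geq0}f_n(x)$ for each $x\in U$. It is \emph{entire} if $U=E$. An entire map is a \emph{power series} if the sum converges uniformly on each bounded set.
\end{defi}

Between Banach spaces, these holomorphic maps are the usual ones, and power series are the entire maps of bounded type (see~\cite{Muj86} and~\cite[Section 7]{KM97}).

\paragraph{The Cauchy inequality.}
For $y\in U$ and $\ell\in F'$, the series $\sum_n\ell(f_n(y))\lambda^n$ converges to $\ell(f(\lambda y))$ on a disc of radius greater than $1$. Therefore
\begin{equation}\label{eq:formula}
\ell(f_n(y))=\int_\TT\lambda^{-n}\,\ell(f(\lambda y)).
\end{equation}
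By the Hahn--Banach theorem, every continuous seminorm $q$ on $F$ satisfies
\begin{equation}\label{eq:cauchy}
q(f_n(y))\leq\sup_{\lambda\in\TT}q(f(\lambda y)).
\end{equation}

\begin{prop}[see \cite{KT15}]\label{prop:bounded}
An entire map is a power series if and only if it is bounded on bounded sets.
\end{prop}

\begin{proof}
A uniform limit of bounded maps is bounded. Conversely, let $b$ be a disk such that $f(2b)$ is bounded. Then~\eqref{eq:cauchy} gives $\sup_b q\circ f_n\leq2^{-n}\sup_{2b}q\circ f$, so the series converges uniformly on $b$.
\end{proof}

\subsection{Weak topologies and completeness}

We regard $X$ as a subspace of $X''$. The weak$^*$ topology of $X''$ induces the weak topology on $X$. The closed unit ball of $X''$ is weak$^*$ compact, and $B$ is weak$^*$ dense in it by Goldstine's theorem.

\begin{defi}
Let $A\subset E$. A function $\varphi:A\to[-\infty,\infty)$ is \emph{weakly locally bounded above on $A$} if every $x\in A$ has a weak neighbourhood $W$ such that $\sup_{W\cap A}\varphi<\infty$. A complex function $f$ is \emph{weakly locally bounded on $A$} if $|f|$ has this property.
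\end{defi}

A complex function whose restriction to $A$ is weakly continuous is weakly locally bounded on $A$. The next lemma puts this condition in the form required by the Cauchy inequality.

\begin{lemma}\label{lem:disc}
Let $\varphi:B^\circ\to[-\infty,\infty)$ be weakly locally bounded above on $rB$ for every $r<1$. Let $x\in X$ and $\|x\|<\rho'<\rho''$. There are a weak neighbourhood $W$ of $x$ and $M\geq1$ such that
$$\varphi(\lambda y/\rho'')\leq M\qquad\text{for all }\lambda\in\DD\text{ and }y\in W\cap\rho'B.$$
\end{lemma}

\begin{proof}
Set $r=\rho'/\rho''$. The set $K=\DD x/\rho''$ is a compact subset of $rB$. Cover it by finitely many sets $x_i+W_i$, where $W_i$ is an absolutely convex weakly open neighbourhood of $0$ and $\varphi$ is bounded above on $(x_i+2W_i)\cap rB$. With $W_0=\bigcap_iW_i$, the function $\varphi$ is bounded above on $(K+W_0)\cap rB$. Take $W=x+\rho''W_0$.
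\end{proof}

\paragraph{Ekeland's principle.}
Completeness enters the main argument through the following statement.

\begin{prop}[\cite{Eke74}]\label{prop:ekeland}
Let $(M,d)$ be a complete metric space, and let $\Phi:M\to[-\infty,\infty)$ be upper semicontinuous and bounded above. If $\Phi(p_0)>-\infty$ and $\varepsilon>0$, there is $p\in M$ such that $\Phi(p)\geq\Phi(p_0)$ and
$$\Phi(p')\leq\Phi(p)+\varepsilon\,d(p,p')\qquad\text{for all }p'\in M.$$
\end{prop}

\section{A growth function on the bidual}\label{sec:growth}

Throughout this section $X$ is a Banach space. Our aim is to estimate the radius of uniform convergence of a series of monomials from its behaviour near the points of $X$, for the weak topology. Only three properties of the monomials are used, and we begin by isolating them. The constant $-\infty$ counts as a subharmonic function.

\subsection{Admissible sequences}

\begin{defi}
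A sequence of functions $u_n:X\to[-\infty,\infty)$, $n\geq1$, is \emph{admissible} if:
\begin{enumerate}
\item $\lambda\mapsto u_n(y+\lambda e)$ is subharmonic on $\CC$ for all $y,e\in X$;
\item $u_n(sy)=u_n(y)+\log s$ for all $y\in X$ and $s>0$;
\item there is $C>0$ such that $u_n(y)\leq\log(C\|y\|)$ for all $n$ and $y$.
\end{enumerate}
Its \emph{rate} is the number $L\in[0,C]$ defined by $\log L=\limsup_n\sup_Bu_n$.
\end{defi}

The main example is $u_n=\frac1n\log|f_n|$, where the $f_n$ are scalar $n$-monomials with $\sup_B|f_n|\leq C^n$. The series $\sum_nf_n$ then converges uniformly on $rB$ whenever $rL<1$.

\begin{defi}
The \emph{growth function} of an admissible sequence is defined, for $a\in X''$ and $\rho\geq0$, by
$$v(a,\rho)=\inf_{W,\,\rho',\,N}\ \sup\{u_n(y)\mid n\geq N,\ y\in W\cap\rho'B\}.$$
Here $W$ ranges over the weak$^*$ open neighbourhoods of $a$, $\rho'$ over $(\rho,\infty)$ and $N$ over the positive integers. The supremum of the empty set is $-\infty$.
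\end{defi}

The points $y$ in this definition belong to $X$, so the $u_n$ need not be extended to the bidual. We now fix an admissible sequence, with constant $C$, rate $L$ and growth function $v$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The function $v$ is upper semicontinuous on $X''\times[0,\infty)$ when $X''$ carries the weak$^*$ topology, hence also when it carries the norm topology.
\item One has $v(a,\rho)\leq\log(C\rho)$, and $v(a,\rho)=-\infty$ if $\|a\|>\rho$.
\item If $L>0$, there is $z\in X''$ with $\|z\|\leq1$ such that $v(sz,s)\geq\log(sL)$ for all $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. If a triple $(W,\rho',N)$ shows that $v(a,\rho)<c$, then the same triple shows that $v<c$ on $W\times[0,\rho')$.

2. The inequality follows from the third condition of admissibility. If $\rho<\rho'<\|a\|$, then $a$ has a weak$^*$ neighbourhood which misses $\rho'B$.

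3. Choose $n_k\to\infty$ and $y_k\in B$ with $u_{n_k}(y_k)\to\log L$, and let $z$ be a weak$^*$ cluster point of $(y_k)$. Every weak$^*$ neighbourhood of $sz$ contains $sy_k$ for infinitely many $k$, and $u_{n_k}(sy_k)\to\log(sL)$.
\end{proof}

A bound on $v$ along a circle gives a uniform bound on the $u_n$ near that circle, as in Hartogs' lemma.

\begin{lemma}\label{lem:uniform}
Let $a:\TT\to X''$ be norm continuous, and let $r:\TT\to[0,\infty)$ and $\alpha:\TT\to\RR$ be continuous. Assume that $v(a(\lambda),r(\lambda))<\alpha(\lambda)$ on $\TT$. Then there are an absolutely convex weak$^*$ open neighbourhood $W$ of $0$, a number $\delta>0$ and an integer $N$ such that
$$u_n(y)\leq\alpha(\lambda)\qquad\text{whenever }\lambda\in\TT,\ n\geq N,\ y\in(a(\lambda)+W)\cap(r(\lambda)+\delta)B.$$
\end{lemma}

\begin{proof}
For $\mu\in\TT$, pick $c_\mu$ with $v(a(\mu),r(\mu))<c_\mu<\alpha(\mu)$. By the definition of $v$, there are an absolutely convex weak$^*$ open neighbourhood $W_\mu$ of $0$, a number $\delta_\mu>0$ and an integer $N_\mu$ such that
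$$u_n\leq c_\mu\quad\text{on }(a(\mu)+2W_\mu)\cap(r(\mu)+2\delta_\mu)B,\qquad n\geq N_\mu.$$
For $\lambda$ in some open arc around $\mu$ we have $a(\lambda)\in a(\mu)+W_\mu$, $r(\lambda)<r(\mu)+\delta_\mu$ and $\alpha(\lambda)>c_\mu$. Finitely many such arcs cover $\TT$. Take the intersection of the corresponding $W_\mu$, the least $\delta_\mu$ and the greatest $N_\mu$.
\end{proof}

\subsection{A mean value inequality}

A vector $e\in B$ which is weak$^*$ close to $z\in X''$ can be read in two ways, as an approximation of $z$ or as a fixed element of $X$. Each reading gives a bound for the $u_n$ on a disc in the direction $e$. If the choices are made in the right order, both bounds hold at once, and we may integrate their minimum.

\begin{prop}\label{prop:mean}
Let $a,z\in X''$ with $\|z\|\leq1$, and let $\rho\geq0$. Let $g$ be a scalar function holomorphic near $\DD$, with $g(0)=0$. Let $\alpha,\beta:\TT\to\RR$ be continuous functions such that, for all $\lambda\in\TT$,
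\begin{align}
v\big(a+g(\lambda)e,\ \rho+|g(\lambda)|\big)&\leq\alpha(\lambda)\qquad\text{for every }e\in B,\label{eq:alpha}\\
v\big(a+g(\lambda)z,\ \rho+|g(\lambda)|\big)&\leq\beta(\lambda).\label{eq:beta}
\end{align}
Then
$$v(a,\rho)\leq\int_\TT\min(\alpha,\beta).$$
\end{prop}

\begin{proof}
Fix $\eta>0$. First apply Lemma~\ref{lem:uniform} to the functions $a+gz$, $\rho+|g|$ and $\beta+\eta$, as~\eqref{eq:beta} allows. It gives $W_1$, $\delta_1$ and $N_1$. Since $g$ is bounded on $\TT$, Goldstine's theorem provides $e\in B$ such that
$$g(\lambda)(e-z)\in\tfrac12W_1\qquad\text{for all }\lambda\in\TT.$$
With this $e$ fixed, apply Lemma~\ref{lem:uniform} to $a+ge$, $\rho+|g|$ and $\alpha+\eta$, as~\eqref{eq:alpha} allows. It gives $W_2$, $\delta_2$ and $N_2$. Set
$$W=\tfrac12W_1\cap W_2,\qquad\delta=\min(\delta_1,\delta_2),\qquad N=\max(N_1,N_2).$$

Let $n\geq N$ and $y\in(a+W)\cap(\rho+\delta)B$. For $\lambda\in\TT$, the point $y+g(\lambda)e$ of $X$ has norm at most $\rho+|g(\lambda)|+\delta$. It lies in $a+g(\lambda)e+W_2$. It also lies in $a+g(\lambda)z+W_1$, because
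$$(y-a)+g(\lambda)(e-z)\in\tfrac12W_1+\tfrac12W_1=W_1.$$
Hence $u_n(y+g(\lambda)e)\leq\min(\alpha(\lambda),\beta(\lambda))+\eta$ on $\TT$. The function $\lambda\mapsto u_n(y+g(\lambda)e)$ is subharmonic near $\DD$, being a subharmonic function of $g(\lambda)$. Its value at $0$ is $u_n(y)$, so
$$u_n(y)\leq\int_\TT\min(\alpha,\beta)+\eta.$$
By definition, $v(a,\rho)$ obeys the same bound. Let $\eta$ tend to $0$.
\end{proof}

The choice $g(\lambda)=c\lambda$ would be enough for the study of entire maps. The optimal constant requires discs whose boundaries are almost real in mean.

\begin{lemma}\label{lem:thin}
For every $\theta<1$ there is a function $h$, holomorphic near $\DD$, such that $h(0)=0$ and
$$\int_\TT|\re h|>\theta\int_\TT|h|.$$
\end{lemma}

\begin{proof}
For $0<r<1$ let $h_r(\lambda)=ir\lambda/(1-r\lambda)$. On $\TT$ we have $\im h_r=(P_r-1)/2$, where $P_r$ is the Poisson kernel. Thus $\int_\TT|\im h_r|\leq1$, and $\int_\TT|\re h_r|\geq\int_\TT|h_r|-1$. By Fatou's lemma, $\int_\TT|h_r|\to\infty$ as $r\to1$. Take $r$ close enough to $1$.
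\end{proof}

\subsection{From $X''$ to $X$}

By Lemma~\ref{lem:basic}, the rate is realized at some point $z$ of the bidual. We maximize $v$ approximately over $X+\CC z$, with a penalty on the coefficient of $z$. The mean value inequality then forces this coefficient to vanish.

\begin{theorem}\label{thm:core}
If $v(x,\rho)\leq\log\rho$ for all $x\in X$ and $\rho>0$, then $L\leq3$.
\end{theorem}

\begin{proof}
We may assume that $L>0$. Let $z$ be as in Lemma~\ref{lem:basic}. Fix $\kappa>2$, and then $\varepsilon>0$ with $2(1+2\varepsilon)<\kappa$. By Lemma~\ref{lem:thin}, there is $h$ holomorphic near $\DD$ with $h(0)=0$ and
\begin{equation}\label{eq:h}
(1+2\varepsilon)\int_\TT|h|<\frac\kappa2\int_\TT|\re h|.
\end{equation}

The space $M=X\times\CC\times[0,\infty)$ is complete for the sum of the distances of its three factors. Define
$$\Phi(x,t,\rho)=v(x+tz,\rho)-\rho-\kappa|t|.$$
By Lemma~\ref{lem:basic}, $\Phi$ is upper semicontinuous, and $\Phi(x,t,\rho)\leq\log(C\rho)-\rho\leq\log C-1$. For $s=1/(1+\kappa)$, the same lemma gives $\Phi(0,s,s)\geq\log(sL)-1$. Proposition~\ref{prop:ekeland} yields a point $p=(x,t,\rho)$ such that
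\begin{gather}
\Phi(p)\geq\log\frac L{1+\kappa}-1,\label{eq:low}\\
\Phi(p')\leq\Phi(p)+\varepsilon\,d(p,p')\qquad\text{for all }p'\in M.\label{eq:max}
\end{gather}
Set $a=x+tz$ and $v_0=v(a,\rho)$. By~\eqref{eq:low}, $v_0$ is finite, and so $\rho>0$.

Let $\zeta\in\CC$ and $e\in B$. The points $(x+\zeta e,t,\rho+|\zeta|)$ and $(x,t+\zeta,\rho+|\zeta|)$ are within distance $2|\zeta|$ of $p$. At these two points,~\eqref{eq:max} gives
\begin{align}
v(a+\zeta e,\rho+|\zeta|)&\leq v_0+(1+2\varepsilon)|\zeta|,\label{eq:one}\\
v(a+\zeta z,\rho+|\zeta|)&\leq v_0+(1+2\varepsilon)|\zeta|+\kappa\big(|t+\zeta|-|t|\big).\label{eq:two}
\end{align}

Suppose that $t\neq0$. For $\sigma>0$, apply Proposition~\ref{prop:mean} with $g=\sigma th$, taking for $\alpha(\lambda)$ and $\beta(\lambda)$ the right-hand sides of~\eqref{eq:one} and~\eqref{eq:two} at $\zeta=g(\lambda)$. After subtracting $v_0$ and dividing by $\sigma|t|$, we get
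$$0\leq(1+2\varepsilon)\int_\TT|h|+\kappa\int_\TT\min\Big(0,\frac{|1+\sigma h|-1}\sigma\Big).$$
As $\sigma\to0$, the quotient tends to $\re h$ uniformly on $\TT$. Since $\int_\TT\re h=0$, we have $\int_\TT\min(0,\re h)=-\frac12\int_\TT|\re h|$. The limiting inequality therefore contradicts~\eqref{eq:h}.

So $t=0$, and the hypothesis applies to the point $a=x$ of $X$:
$$\Phi(p)=v(x,\rho)-\rho\leq\log\rho-\rho\leq-1.$$
With~\eqref{eq:low}, this gives $L\leq1+\kappa$. Finally let $\kappa$ tend to $2$.
\end{proof}

\section{Weakly continuous holomorphic maps}\label{sec:main}

We now verify the hypothesis of Theorem~\ref{thm:core} by means of the Cauchy inequality. We treat functions on a ball first, then entire maps, and then the sequential form of weak continuity.

\subsection{Functions on a ball}

\begin{theorem}\label{thm:third}
Let $X$ be a Banach space and let $f:B^\circ\to\CC$ be holomorphic. Assume that $f$ is weakly locally bounded on $rB$ for every $r<1$. Then, for every $r<1/3$, the Taylor series of $f$ at $0$ converges uniformly on $rB$, and $f$ is bounded on $rB$.
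\end{theorem}

\begin{proof}
Write $f=\sum_nf_n$, and set $u_n=\frac1n\log|f_n|$ for $n\geq1$. A weak neighbourhood of $0$ contains a ball, so $f$ is bounded on some ball centred at $0$. By~\eqref{eq:cauchy}, there is $C$ such that $\sup_B|f_n|\leq C^n$ for all $n\geq1$. Thus $(u_n)$ is admissible.

Let $x\in X$ and $\rho>0$. If $\|x\|>\rho$, then $v(x,\rho)=-\infty$. Otherwise, take $\rho<\rho'<\rho''$, and let $W$ and $M$ be given by Lemma~\ref{lem:disc} for $\varphi=|f|$. The inequality~\eqref{eq:cauchy} at the point $y/\rho''$ gives
$$u_n(y)\leq\log\rho''+\frac{\log M}n\qquad\text{for all }y\in W\cap\rho'B.$$
Hence $v(x,\rho)\leq\log\rho''$. As $\rho''>\rho$ is arbitrary, $v(x,\rho)\leq\log\rho$.

By Theorem~\ref{thm:core}, $\limsup_n(\sup_B|f_n|)^{1/n}\leq3$. So $\sum_n\sup_{rB}|f_n|$ is finite for $r<1/3$.
\end{proof}

There is a plurisubharmonic version, in which sublevel sets take the place of monomials. It uses two classical facts (see~\cite[Chapter VIII]{Muj86}). The strict sublevel sets of a plurisubharmonic function on a convex open set are pseudoconvex. If $U\subset X$ is a pseudoconvex open set containing $0$, then $y\mapsto-\log\sup\{r>0\mid r\DD y\subset U\}$ is plurisubharmonic on $X$.

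\begin{prop}
Let $\varphi$ be plurisubharmonic on $B^\circ$, and weakly locally bounded above on $rB$ for every $r<1$. Then $\varphi$ is bounded above on $rB$ for every $r<1/3$.
\end{prop}

\begin{proof}
After subtracting a constant, we may assume that $\varphi<1$ on a ball $cB$ with $0<c<1$. Set
$$U_n=\{y\in B^\circ\mid\varphi(y)<n\},\qquad u_n(y)=-\log\sup\{r>0\mid r\DD y\subset U_n\}.$$
This sequence is admissible with $C=1/c$. In the situation of Lemma~\ref{lem:disc}, we have $u_n\leq\log\rho''$ on $W\cap\rho'B$ for all $n>M$. As in the previous proof, Theorem~\ref{thm:core} applies and gives $L\leq3$. So if $0<r<1/3$, then $\sup_Bu_n<-\log r$ for some $n$, which implies $rB\subset U_n$.
\end{proof}

\subsection{Entire maps}

For entire maps the loss of a factor $3$ does no harm. We pass to general spaces as in~\cite{KT15}, using linear forms on the codomain and disks in the domain.

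\begin{theorem}\label{thm:mackey}
Let $E$ be Mackey-complete and let $f:E\to F$ be entire. Assume that, for each $\ell\in F'$, the function $\ell\circ f$ is weakly locally bounded on every bounded subset of $E$. Then $f$ is a power series.
\end{theorem}

\begin{proof}
Let $b$ be a closed disk of $E$ and let $\ell\in F'$. The function $y\mapsto\ell(f(4y))$ is entire on the Banach space $E_b$. The balls of $E_b$ are bounded in $E$, and the weak topology of $E_b$ is finer than the one induced by the weak topology of $E$. So this function satisfies the hypothesis of Theorem~\ref{thm:third}, and it is bounded on $\frac14b$. In other words, $\ell(f(b))$ is bounded.

By Mackey's theorem $f(b)$ is bounded, and Proposition~\ref{prop:bounded} applies.
\end{proof}

The hypothesis holds in particular when $f$ is continuous on bounded sets for the weak topologies of $E$ and $F$. To reach uniform continuity we use the known polynomial case.

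\begin{prop}[\cite{AHV83}]\label{prop:poly}
Let $P:X\to Y$ be a monomial between Banach spaces, where $Y$ carries its norm topology.
\begin{enumerate}
\item If $P$ is weakly continuous on bounded sets, then it is weakly uniformly continuous on bounded sets.
\item If $P$ is weakly sequentially continuous, then it maps weakly Cauchy sequences to convergent sequences.
\end{enumerate}
\end{prop}

\begin{theorem}\label{thm:ahv}
For all complex Banach spaces $X$ and $Y$,
$$H_w(X,Y)=H_{wu}(X,Y).$$
\end{theorem}

\begin{proof}
Let $f=\sum_nf_n$ belong to $H_w(X,Y)$. We first check that each $f_n$ is weakly continuous on each ball $RB$. Let $x\in RB$ and $\eta>0$. The circle $\TT x$ is compact. Covering it as in the proof of Lemma~\ref{lem:disc}, we find an absolutely convex weak neighbourhood $W$ of $0$ such that
$$\|f(\lambda y)-f(\lambda x)\|\leq\eta\qquad\text{for all }\lambda\in\TT\text{ and }y\in(x+W)\cap RB.$$
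By~\eqref{eq:formula}, $\|f_n(y)-f_n(x)\|\leq\eta$ for these $y$.

By Proposition~\ref{prop:poly}, the partial sums of $\sum_nf_n$ are weakly uniformly continuous on $RB$. By Theorem~\ref{thm:mackey}, they converge to $f$ uniformly on $RB$. Hence $f\in H_{wu}(X,Y)$. The other inclusion holds by definition.
\end{proof}

\subsection{Weakly compact sets}

We can now determine the spaces for which the theorems of~\cite{Din83} and~\cite{Car02} hold. We use the following consequence of the work of Rosenthal and of Bourgain, Fremlin and Talagrand (see~\cite{BFT78} and~\cite{Gut93}): if a Banach space contains no isomorphic copy of $\ell_1$, then every point in the weak closure of a bounded set is the weak limit of a sequence from that set.

\begin{theorem}\label{thm:l1}
For a Banach space $X$, the following are equivalent.
\begin{enumerate}
\item $X$ contains no isomorphic copy of $\ell_1$.
\item Every entire function on $X$ which is bounded on weakly compact sets is a power series.
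\item Every weakly sequentially continuous entire function on $X$ is a power series.
\end{enumerate}
\end{theorem}

\begin{proof}
$1\Rightarrow2$. Let $f$ be an entire function which is not a power series. By Theorem~\ref{thm:mackey}, there are $R>0$ and $x\in RB$ such that $f$ is unbounded on $W\cap RB$ for every weak neighbourhood $W$ of $x$. So $(x,0)$ is in the weak closure of the bounded set
$$\{(y,1/k)\mid y\in RB,\ k\geq1,\ |f(y)|\geq k\}\subset X\times\CC.$$
The space $X\times\CC$ contains no copy of $\ell_1$. Hence some sequence $(y_j,1/k_j)$ from this set converges weakly to $(x,0)$. Then $k_j\to\infty$, and $f$ is unbounded on the weakly compact set $\{x\}\cup\{y_j\mid j\geq1\}$.

$2\Rightarrow3$. Weakly compact sets are weakly sequentially compact, by the Eberlein--\v Smulian theorem. So a weakly sequentially continuous function is bounded on them.

$3\Rightarrow1$. This implication is a standard use of summing operators (see~\cite{DJT95}, and compare~\cite{Gut93}). Suppose that $X$ contains $\ell_1$. The inclusion $\ell_1\to\ell_2$ is $2$-summing, so it extends to a $2$-summing operator $T:X\to\ell_2$. Such an operator maps weakly convergent sequences to norm convergent ones. The entire function $f(x)=\sum_{n\geq1}(Tx)_n^n$ is therefore weakly sequentially continuous. It satisfies $f(2e_n)=2^n$ on the basis $(e_n)$ of $\ell_1$, so it is not a power series.
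\end{proof}

This has a consequence in every Banach space. Call an operator \emph{Rosenthal} if the image of every bounded sequence has a weakly Cauchy subsequence. Every Rosenthal operator factors through a Banach space containing no copy of $\ell_1$~\cite{Hei80}.

\begin{coro}
Let $f$ be an entire function on a Banach space $X$, and let $(x_k)$ be a weakly Cauchy sequence in $X$. If $f$ is bounded on weakly compact sets, then $(f(x_k))$ is bounded. If $f$ is weakly sequentially continuous, then $(f(x_k))$ converges.
\end{coro}

\begin{proof}
Define $T:\ell_1\to X$ by $Te_k=x_k$. Its adjoint takes values in the space of convergent sequences, which is separable. By a diagonal argument, $T$ is a Rosenthal operator. Write $T=SR$, where $S:Z\to X$ and $Z$ contains no copy of $\ell_1$.

Under either hypothesis, $f\circ S$ is bounded on weakly compact sets. By Theorem~\ref{thm:l1} it is a power series. Hence $\sum_nf_n$ converges uniformly on $\{x_k\mid k\geq1\}$, which gives the first claim.

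Under the second hypothesis, each $f_n$ is weakly sequentially continuous, by~\eqref{eq:formula} and dominated convergence. So each sequence $(f_n(x_k))_k$ converges by Proposition~\ref{prop:poly}. Uniform convergence of the series gives the second claim.
\end{proof}

\section{The radius $1/3$ cannot be improved}\label{sec:sharp}

In a reflexive space, the hypothesis of Theorem~\ref{thm:third} gives boundedness on $rB$ for every $r<1$, by weak compactness. Every other separable space has an equivalent norm for which the theorem is exact.

\begin{prop}\label{prop:sharp}
Let $X$ be a separable non-reflexive Banach space. There are an equivalent norm on $X$, with closed unit ball $B$, and an entire function $f$ on $X$ which is weakly continuous on $rB$ for every $r<1$ and unbounded on $\frac13B$. On $\ell_1$, the usual norm will do.
\end{prop}

\begin{proof}
We first recall James's construction. Take $z\in X''$ with $d=\dist(z,X)>0$, and a dense sequence $(x_n)$ in $X$. For a finite-dimensional subspace $D\subset X$, the restriction of $z$ to $D^\perp\subset X'$ has norm $\dist(z,D)\geq d$. So we can choose inductively:
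\begin{itemize}
\item $\ell_n\in X'$ of norm at most $2/d$, vanishing on $x_1,\dots,x_n,y_1,\dots,y_{n-1}$, with $z(\ell_n)=1$;
\item $y_n\in X$ of norm at most $\|z\|+1$, with $\ell_j(y_n)=1$ for $j\leq n$, by Helly's lemma.
\end{itemize}
Both sequences are bounded, and $\ell_n\to0$ pointwise. Moreover $\ell_n(y_m)$ equals $1$ if $n\leq m$ and $0$ otherwise. Choose $c>0$ with $c\|y_m\|\leq1$ for all $m$, and define the equivalent norm
$$p(y)=\max\Big(c\|y\|,\ \sup_{j<n}\big(|\ell_1(y)-\ell_j(y)|+|\ell_j(y)-\ell_n(y)|+|\ell_n(y)|\big)\Big).$$
Then $p(y_m)=1$ for all $m$. On the space of summable sequences we may take instead $\ell_n(y)=\sum_{i\geq n}y(i)$, $y_m=e_m$ and $c=1$, and $p$ is then the usual norm.

Set
$$f(y)=\sum_{n\geq1}\big(27\,\ell_1(y)\,\ell_n(y)^2\big)^n.$$
Since $(\ell_n)$ is bounded and tends to $0$ pointwise, the series converges uniformly on a norm neighbourhood of each point. So $f$ is entire. We have $f(y_m/3)=m$, so $f$ is unbounded on $\frac13B$.

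Let $r<1$ and $x\in rB$. Choose $\delta>0$ with $r+2\delta<1$, and then $j$ with $|\ell_j(x)|<\delta$. The set $A=\{y\in rB\mid|\ell_j(y)|<\delta\}$ is a relative weak neighbourhood of $x$ in $rB$. For $y\in A$ and $n>j$,
$$|\ell_1(y)|+2|\ell_n(y)|\leq p(y)+2\delta\leq r+2\delta.$$
By the inequality of arithmetic and geometric means, $27|\ell_1(y)||\ell_n(y)|^2\leq(r+2\delta)^3<1$. So the series converges uniformly on $A$. Its terms are weakly continuous, and therefore the restriction of $f$ to $rB$ is weakly continuous at $x$.
\end{proof}

Theorem~\ref{thm:mackey} also fails without a completeness hypothesis. Let $E$ be the space of finitely supported sequences with the supremum norm, and let
$$f(x)=\sum_{n\geq1}\ \prod_{k=1}^nx_k^{2^{n-k}}.$$
Fix $R\geq1$, a point $x$ of norm at most $R$, and an index $k$ with $x_k=0$. On the set where $\|y\|\leq R$ and $|y_k|<(2R)^{-2^k}$, the term of index $n\geq k$ has modulus at most $2^{-2^n}$. So $f$ is entire and weakly continuous on bounded sets. However $f(e_1+\dots+e_m)=m$, and $f$ is unbounded on the unit ball.

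\section*{Conclusion}

Kerjean and Tasson showed that a power series can be recognized through the weak topology of its codomain. On a Mackey-complete space, local boundedness on bounded sets for the weak topology of the domain is also enough to make an entire map a power series. This settles the problem of Aron, Herv\'es and Valdivia for all Banach spaces.

The local theorem attaches to each Banach space a best radius, which lies between $1/3$ and $1$. It equals $1$ for reflexive spaces and $1/3$ for $\ell_1$. It would be interesting to express this radius in terms of the position of $X$ in its bidual.

\end{document}
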